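# A constant-factor approximation for vertex deletion to every minor-closed class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every proper minor-closed class $\mathcal C$, we give a randomized polynomial-time constant-factor approximation for the minimum number of vertices whose deletion puts a graph in $\mathcal C$. In particular, Vertex Planarization has a constant-factor approximation. We also prove that this number is $O(\nu^*\log(2+\nu^*))$, where $\nu^*$ is the maximum value of a fractional packing of subgraphs not in $\mathcal C$. This bound is tight whenever $\mathcal C$ contains all forests, and it extends to any finite set of forbidden topological minors.

## 1. Introduction

Graphs are finite and simple. For a class $\mathcal C$, let $\tau_{\mathcal C}(G)$ be the least size of a set $X\subseteq V(G)$ with $G-X\in\mathcal C$. A class is *proper* if it is nonempty and does not contain all graphs.

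Robertson and Seymour [21] proved that a graph with no $k+1$ disjoint non-planar subgraphs can be drawn in a surface of genus at most $k$ after deleting $f(k)$ vertices. The surface cannot be avoided: a large toroidal grid is far from planar, but has no two disjoint non-planar subgraphs. So disjoint obstructions do not measure the distance to planarity. This leaves two basic questions, for planarity and for every other minor-closed class. How closely can the distance be certified by packing obstructions? And how closely can it be computed?

### Previous results

**Approximation.** If $\mathcal C$ excludes a planar graph, then $\tau_{\mathcal C}$ has a constant-factor approximation, by Fomin, Lokshtanov, Misra and Saurabh [8]; see also [11].

For planarity, Kawarabayashi and Sidiropoulos [13] obtained ratio $O(n^\varepsilon)$ in polynomial time and a polylogarithmic ratio in quasi-polynomial time. Jansen and Włodarczyk [12] improved these ratios to $O(\tau^\varepsilon)$ and $O(\log^{32}\tau)$, respectively. All four algorithms are randomized, and to my knowledge the last two are the best known. The paper [12] calls a constant ratio a major open problem. It also records that none was known for any proper minor-closed class containing all planar graphs.

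**Packing and covering.** If $\mathcal C$ excludes a planar graph, then every graph has $k$ disjoint subgraphs outside $\mathcal C$ or has $\tau_{\mathcal C}=O(k\log k)$, by Cames van Batenburg, Huynh, Joret and Raymond [3].

For general $\mathcal C$, Liu [16] proved Thomas' conjecture that $\tau_{\mathcal C}$ is bounded by a function of the half-integral packing number $k$. Paul, Protopapas, Thilikos and Wiederrecht [19] obtained the bound $2^{k^{O_{\mathcal C}(1)}}$. I know of no better general bound for fractional packings.

### New results

**Theorem 1.** *For every proper minor-closed class $\mathcal C$ there are a constant $C$ and a randomized algorithm with the following property. Given a graph $G$, it runs in expected polynomial time and always returns a set $X$ with $G-X\in\mathcal C$ and $|X|\le C\,\tau_{\mathcal C}(G)$.*

The excluded minors need not be connected. So Theorem 1 covers both classes in [21]: graphs of genus at most $k$, and graphs with no $k+1$ disjoint non-planar subgraphs. When $\mathcal C$ is infinite, there is no polynomial-time approximation scheme unless P = NP [17].

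Let $\mathcal F$ be a finite nonempty set of non-null graphs. An *$\mathcal F$-subdivision* in $G$ is a subgraph that is a subdivision of a member of $\mathcal F$. A *hitting set* is a vertex set meeting every $\mathcal F$-subdivision, and $\tau_{\mathcal F}(G)$ is the least size of one. Let $\nu^*_{\mathcal F}(G)$ be the largest total weight that can be put on $\mathcal F$-subdivisions so that each vertex lies in subdivisions of total weight at most 1.

By the graph minor theorem [20, XX], every proper minor-closed class consists of the graphs with no $\mathcal F$-subdivision, for some finite $\mathcal F$. For such an $\mathcal F$ we have $\tau_{\mathcal C}=\tau_{\mathcal F}$.

**Theorem 2.** *Fix $\mathcal F$, and write $\tau=\tau_{\mathcal F}(G)$ and $\nu^*=\nu^*_{\mathcal F}(G)$.*

1. *Every graph $G$ satisfies $\nu^*\le\tau\le O_{\mathcal F}(\nu^*\log(2+\nu^*))$.*
2. *If $G$ has no $K_t$ minor, then $\tau\le O_{\mathcal F,t}(\nu^*)$.*
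3. *A hitting set of size $O_{\mathcal F}(\tau\log(2+\tau))$ can be found in deterministic polynomial time.*
4. *The upper bound in (1) is tight up to a constant factor whenever $\mathcal F$ defines a minor-closed class containing all forests.*

Theorem 2 concerns fractional packings. It does not improve the half-integral bound of [19].

### Method

Given vertex weights $x$, we look for a small hitting set or an $\mathcal F$-subdivision of small weight.

- Section 3 shows that in a region where any two heavy sets are joined by many disjoint light paths, every $\mathcal F$-subdivision can be rerouted to a light one.
- Section 4 cuts any graph into pieces contained in such regions, using a bounded number of ordinary low-diameter decompositions.
- Section 5 combines these steps and proves Theorem 2.
- Section 6 removes the logarithm for minor-closed classes. If a cheap low-diameter decomposition is not found, then a dense minor shows how to improve $x$.

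Several supporting ideas come from earlier work. These are region growing [10], iterative reweighting [2], star contraction [5], and repeatedly improving a current solution by a partitioning step [11]. Lemma 3.2 is in the spirit of token-moving arguments for linkages [9]. Lemma 4.3 is related to ball growing for multiroute cuts [15].

## 2. Conventions and tools

A *weighting* is a function $x:V(G)\to\mathbb R_{\ge0}$. The weight $x(F)$ of a set, subgraph or family of paths is the total weight of its vertices. A vertex set is *connected* if it induces a non-null connected subgraph. An *$A$–$B$ path* starts in $A$ and ends in $B$, and may be a single vertex. "Disjoint" means vertex-disjoint. In algorithmic statements, weights are rational, $n=|V(G)|$, and $\mathcal C$, $\mathcal F$ and the constants derived from them are fixed.

A *pattern of order $h$* is a set of $h$ pairs of vertices, with all $2h$ vertices distinct. These vertices are its *terminals*. A *linkage* for the pattern is a union of disjoint paths joining the pairs.

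We sometimes pass to a minor in which the terminals lie in distinct branch sets, and regard those branch sets as the terminals. A linkage in the minor then *lifts* to a linkage in the original graph, inside the branch sets it uses.

We use the following known results.

**(T1) Irrelevant vertices** ([20, XIII, XXI, XXII]; see also [14]). For every $h$ there is $w=w(h)$ with this property: if a pattern of order at most $h$ has a linkage in a graph of treewidth greater than $w$, then it has a linkage that misses some vertex. For fixed $h$, a linkage can be found in polynomial time if one exists. Hence so can a subdivision of a fixed graph.

**(T2) The grid theorem** [20, V]. For every $t$ there is $g(t)\ge1$ such that every graph of treewidth at least $g(t)$ contains a subdivided wall of treewidth at least $t$. All degrees in such a subgraph are 2 or 3.

**(T3) Separators.** Let $G$ have treewidth at most $w$, and let $\mu(G)\le1$.

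- (a) Some set of at most $w+1$ vertices leaves only components of weight at most $1/2$.
- (b) For every $\theta>0$ there is a set $Z$ with $|Z|\le2(w+1)/\theta$ such that each component of $G-Z$ has weight at most $\theta$ and at most $2(w+1)$ neighbours.

Both are standard. For (b), root a tree-decomposition. Repeatedly mark a lowest node whose subtree contains undiscarded vertices of weight greater than $\theta$, and discard those vertices. Close the marked nodes under least common ancestors, and let $Z$ be the union of their bags.

**(T4) Confluent flows** (Chen, Kleinberg, Lovász, Rajaraman, Sundaram and Vetta [4]). Let $N\subseteq V(G)$. Suppose a flow sends $\mu(v)$ units from each vertex $v$ to $N$, with at most $\lambda$ units using any vertex. Then one can find in polynomial time disjoint connected sets $B_i$, each meeting $N$, and a weighting $\sigma\le\mu$ supported on their union, such that
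$$\sigma(B_i)\le\lambda\text{ for all }i,\qquad \sigma(G)\ge\mu(G)/3.$$
This is their theorem that a confluent flow of the same congestion satisfies a third of the demand. The sets $B_i$ are the trees of that flow.

**(T5) Padded decompositions** [1, 7]. For every $t$ there is $\beta$ with the following property. Given $\Delta>0$ and a $K_t$-minor-free graph with nonnegative edge lengths, one can sample in polynomial time a partition into sets that each induce a subgraph of diameter at most $\Delta$. Any fixed ball of radius $r$ is split by the partition with probability at most $\beta r/\Delta$.

**(T6) Density** [18]. For every proper minor-closed class there is an integer $d\ge1$ such that its members satisfy $|E|\le d|V|$.

## 3. Rerouting linkages

A weighted graph $(\Gamma,\mu)$ is *$c$-spread* if $\mu(\Gamma)=1$ and, for every set $S$ of fewer than $c$ vertices, some component of $\Gamma-S$ has weight greater than $1/2$. Call this component $\operatorname{big}(S)$. If $S\subseteq S'$ and $|S'|<c$, then $\operatorname{big}(S')\subseteq\operatorname{big}(S)$.

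For $D\le c$, a vertex set is *$D$-small* if it is disjoint from $\operatorname{big}(S)$ for some $S$ with $|S|<D$. If $2D\le c$, the union of two $D$-small sets is $2D$-small.

We will show that a linkage in a spread graph can avoid a fixed fraction of the weight. The first step is to free a connected set that is not small.

**Lemma 3.1.** *For all $h$ and $D\ge2$ there is $c\ge 2D$ with the following property. If $(\Gamma,\mu)$ is $c$-spread and a pattern of order at most $h$ has a linkage, then it has a linkage disjoint from some connected set $K$ that is not $D$-small.*

*Proof.* Put $w=w(h)$, $g=g(6w+6)$ and $c=2Dg$.

Start with the partition of $V(\Gamma)$ into singleton blocks. Repeatedly merge two adjacent $D$-small blocks, provided that they do not both contain terminals and that the pattern still has a linkage in the quotient graph. Let $\Gamma_1$ be the final quotient. Every block is connected and $2D$-small.

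The treewidth of $\Gamma_1$ is at least $g$. Otherwise, by (T3a), deleting some $g$ or fewer blocks leaves only components of weight at most $1/2$. But the union of these blocks is $c$-small, so it misses a connected set of weight greater than $1/2$, a contradiction.

Hence $\Gamma_1$ contains a subdivided wall $W$ of treewidth at least $6w+6$. Let $L$ be a linkage in $\Gamma_1$.

Let $I$ be the set of non-terminal $D$-small blocks that have no $D$-small neighbour. This set is independent. Treat each $u\in I$ as follows:

- if $u$ is on $L$, contract it into a neighbour along $L$;
- if $u$ is on $W$ but not on $L$, contract it into a neighbour along $W$;
- otherwise, delete $u$.

The resulting graph $\Gamma_2$ has vertex set $V(\Gamma_1)\setminus I$ and still has a linkage. Each vertex absorbs at most two others along $L$ and three along $W$. So a tree-decomposition of $\Gamma_2$ of width $w$ would give one of $W$ of width at most $6w+5$. Thus $\Gamma_2$ has treewidth greater than $w$.

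By (T1), some linkage in $\Gamma_2$, and hence some linkage in $\Gamma_1$, misses a block $K\notin I$. This block is not a terminal. If it were $D$-small, it would have a $D$-small neighbour. Since $K$ is unused, the two could be merged, a contradiction. ∎

The next lemma moves unused space through a linkage. A *segment* of a linkage $L$ in a set $Y$ is a maximal subpath of $L$ contained in $Y$.

**Lemma 3.2.** *Let $L$ be a linkage of order at most $h$ in $G$, where $h\ge1$, and let $K$ be a connected set disjoint from $L$. Let $Y_1,\dots,Y_r$ be disjoint subsets of $V(G)\setminus K$. For each $i$, let $T_i$ be a segment in $Y_i$, and let $R_i$ be a path in $G[Y_i]$ from a neighbour of $K$ to $T_i$. Suppose that $R_i$ meets at most $q$ segments in $Y_i$. If $r\ge(3h)^q$, then some linkage for the same pattern is disjoint from some $T_i$.*

*Proof.* We use induction on $q$. The case $q=0$ is vacuous, since $R_1$ meets $T_1$. Let $q\ge1$, and let $u_i$ be the first vertex of $R_i$ on $L$.

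Some path $P$ of $L$ contains at least $3(3h)^{q-1}$ of the vertices $u_i$. Let $u_a$ and $u_b$ be the first and last of them on $P$. Replace $P[u_a,u_b]$ by a path that follows $R_a$ backwards from $u_a$, passes through $K$, and follows $R_b$ to $u_b$. This gives a linkage $L'$ for the same pattern. It is disjoint from the interior $K'$ of $P[u_a,u_b]$.

At least $(3h)^{q-1}$ indices $i$ have $u_i\in K'$. For each of them, every segment of $L$ in $Y_i$ either lies in $K'$ or is a segment of $L'$ in $Y_i\setminus K'$. There are no other segments of $L'$ in this set.

If $T_i\subseteq K'$ for one of these indices, we are done. Otherwise, replace each $R_i$ by its part after its last vertex in $K'$. The new path starts at a neighbour of $K'$ and meets at most $q-1$ segments. Apply induction to $L'$, $K'$ and the sets $Y_i\setminus K'$. ∎

**Proposition 3.3.** *For every $h\ge1$ there are $c$ and $0<\delta<1$ with the following property. If $(\Gamma,\mu)$ is $c$-spread and a pattern of order at most $h$ has a linkage, then it has a linkage of weight at most $1-\delta$. Such a linkage can be found in polynomial time.*

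*Proof.* Put $w=w(h)$ and
$$q=h+2w+2,\qquad r=(3h)^q,\qquad \theta=\frac1{48r},\qquad z=\frac{2(w+1)}\theta,$$
$$D=24z,\qquad \lambda=\frac1{4D},\qquad \delta=\frac1{96(z+h)}.$$
Take $c$ and $K$ from Lemma 3.1. We may assume $\mu(K)<1/4$, since otherwise we are done.

*Step 1: connect much of the weight to $K$.* Consider flows in $\Gamma-K$ to the neighbourhood $N(K)$, in which each vertex $v$ supplies at most $\mu(v)$ and has capacity $\lambda$. By max-flow min-cut, the maximum value is the minimum, over $S\subseteq V(\Gamma)\setminus K$, of
$$\lambda|S|+\mu\bigl(\{v: v\text{ can reach }N(K)\text{ in }\Gamma-K-S\}\bigr).$$
If $|S|\ge D$, the first term is at least $1/4$. If $|S|<D$, then $\operatorname{big}(S)$ meets $K$, so the second term is at least $\mu(\operatorname{big}(S)\setminus K)>1/4$.

By (T4), there are disjoint connected sets $B_i$ in $\Gamma-K$, each adjacent to $K$, and a weighting $\sigma\le\mu$ supported on them, with $\sigma(B_i)\le\lambda$ and total weight at least $1/12$.

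*Step 2: reduce the treewidth.* Start with $\Gamma-K$, which has a linkage. While the current graph has a linkage missing a vertex $v$, do the following. If $v$ lies in a set $B_i$ that still has at least two vertices, contract $v$ into a neighbour in $B_i$ and add their $\sigma$-weights. Otherwise delete $v$.

The final graph $\Gamma'$ has a linkage $L$, and all its linkages use every vertex. By (T1), its treewidth is at most $w$.

If we deleted $\sigma$-weight at least $1/24$, then a lift of $L$ is the required linkage. So assume $\sigma(\Gamma')\ge1/24$. Add to $\Gamma'$ a vertex $\kappa$ representing $K$, to obtain a minor $\Gamma''$ of $\Gamma$. Each surviving set $B_i$ is connected and adjacent to $\kappa$.

*Step 3: shift the linkage.* Apply (T3b) to $\Gamma'$, $\sigma$ and $\theta$, obtaining a set $Z$ with $|Z|\le z$. Call a component of $\Gamma'-Z$ *accessible* if it contains a neighbour of $\kappa$.

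Every $B_i$ that misses $Z$ lies in an accessible component. So the weight outside accessible components is at most $z\lambda=1/96$. The graph $L-Z$ consists of at most $z+h$ paths, and those of weight less than $\delta$ have total weight at most $1/96$.

Consequently, the paths of $L-Z$ that have weight at least $\delta$ and lie in accessible components have total weight at least $1/48$. Each component weighs at most $\theta$. So there are $r$ distinct accessible components $Y_1,\dots,Y_r$, each containing a segment $T_i$ with $\sigma(T_i)\ge\delta$.

Each segment in $Y_i$ either ends a path of $L$ or is followed on that path by a vertex of $N_{\Gamma'}(Y_i)$. So there are at most $h+2(w+1)=q$ segments in $Y_i$. Lemma 3.2 therefore applies in $\Gamma''$ with the unused set $\{\kappa\}$, and gives a linkage avoiding some $T_i$. Its lift avoids $\mu$-weight at least $\delta$.

Every step here and in the two lemmas takes polynomial time. Smallness can be tested by trying all sets of fewer than $D$ vertices, and linkages and walls are found by (T1). ∎

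**Definition.** Let $x$ be a weighting of $G$, and let $\varepsilon>0$. A set $U\subseteq V(G)$ is *$(j,\varepsilon)$-linked* if, for all $A,B\subseteq U$ with $x(A),x(B)\ge\varepsilon$, there are $j$ disjoint $A$–$B$ paths in $G$ of total weight at most $\varepsilon$. It is *$(j,\varepsilon)$-self-linked* if the paths can always be chosen in $G[U]$.

**Corollary 3.4.** *For every $h\ge1$ there are $c_0$ and $C_0$ with the following property. Let $J$ be a union of at most $h$ sets that are $(c_0,\varepsilon)$-self-linked, and let every vertex of $J$ have weight at most $\varepsilon$. If a pattern of order at most $h$ has a linkage in $G[J]$, then one of weight at most $C_0\varepsilon$ can be found in polynomial time.*

*Proof.* Take $c_0=c$ and $\delta$ from Proposition 3.3. Put $s=2(h+2c_0)+1$ and $C_0=2hs^2/\delta$.

Let $L$ be a linkage in $G[J]$ of weight $\Lambda>C_0\varepsilon$. One of the self-linked sets, say $U$, has $x(L\cap U)\ge\Lambda/h\ge s\varepsilon$. Let $\mu$ be the restriction of $x$ to $L\cap U$, scaled to have total weight 1. Every vertex has $\mu$-weight at most $1/s$.

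Cut $L$ greedily into disjoint subpaths $Q_i$ with $1/s\le\mu(Q_i)\le2/s$, leaving weight less than $h/s$ uncovered. There are at most $s$ subpaths, and each has $x(Q_i\cap U)\ge\varepsilon$. Join every two of them by $c_0$ disjoint paths in $G[U]$ of total weight at most $\varepsilon$. Let $F$ be the union of all these paths, so $x(F)\le s^2\varepsilon$.

If $|S|<c_0$, then the subpaths $Q_i$ missed by $S$ lie in one component of $(L\cup F)-S$. Their total $\mu$-weight is at least $1-(h+2c_0)/s>1/2$. So $(L\cup F,\mu)$ is $c_0$-spread. Proposition 3.3 gives a linkage $L'\subseteq L\cup F$ with
$$x(L')\le\Lambda-\frac{\delta\Lambda}h+s^2\varepsilon\le\Bigl(1-\frac\delta{2h}\Bigr)\Lambda.$$
Initially $\Lambda\le n\varepsilon$, so $O(\log n)$ repetitions suffice. ∎

## 4. Decomposing into self-linked sets

A set $X$ is an *$\eta$-cut* for $(G,x)$ if any two vertices, possibly equal, in the same component of $G-X$ are joined by a path **of $G$** of weight at most $\eta$.

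This section builds self-linked sets from a bounded number of $\eta$-cuts. All its constructions take polynomial time. We start with two elementary lemmas.

**Lemma 4.1.** *Suppose every vertex of $G$ has weight at most $\eta$, where $\eta>0$. There are a family $\mathcal P$ of disjoint connected sets, each of weight between $\eta$ and $3\eta$, and a set $Z$ with $|Z|=|\mathcal P|\le x(G)/\eta$, such that every component of $G-Z$ has weight less than $\eta$ or lies in $\bigcup\mathcal P$.*

We call the members of $\mathcal P$ *parts*.

*Proof.* Take a depth-first search forest, so that every edge joins a vertex to one of its ancestors. Let $T_v$ be the set of descendants of $v$, including $v$. We process the vertices from the leaves upwards and assign some of them to parts. After $v$ is processed, every component of the unassigned portion of $T_v$ will have weight less than $\eta$.

To process $v$, consider its component $C$ in the unassigned portion of $T_v$. If $x(C)<\eta$, do nothing. Otherwise form a part $P$ from $v$ and some components of $C-v$, with $\eta\le x(P)\le2\eta$. Call $v$ the *top* of $P$. After this step:

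(∗) Every neighbour of $P\setminus\{v\}$ in $T_v$ is assigned.

Let $Z$ be the set of tops. Consider a component $D$ of the vertices left unassigned at the end. It has weight less than $\eta$.

Suppose a vertex of $D$ has an assigned child. By (∗), this child is the top of a part. Add $D$ to one such part. Each part receives at most one component, because its top has at most one parent.

Otherwise, $D$ is closed under taking descendants. Every neighbour of $D$ is then an assigned ancestor of an adjacent vertex of $D$, and is a top by (∗). So $D$ is a component of $G-Z$. ∎

**Lemma 4.2.** *Let $\mathcal Q$ be a family of $j$ disjoint paths, each starting in a set $A$. There are numbers $0\le\pi^-(v)\le\pi^+(v)\le\infty$ for $v\in V(G)$ such that:*

1. *$\pi^-(v)=0$ for $v\in A$, and $\pi^-(v)\le\pi^+(u)$ whenever $u$ and $v$ are adjacent.*
2. *$\pi^+(v)=\pi^-(v)+x(v)$ for every $v$ not on $\mathcal Q$.*
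3. *For each real $r>0$, at most $j$ vertices $v$ of $\mathcal Q$ satisfy $\pi^-(v)<r\le\pi^+(v)$.*
4. *If $\pi^+(v)<\infty$, there are $j+1$ disjoint paths starting in $A$ whose last vertices are $v$ and the last vertices of $\mathcal Q$. Their total weight is at most $x(\mathcal Q)+\pi^+(v)$.*

*Proof.* Form the usual residual network. It has nodes $v^-$ and $v^+$ for each vertex $v$, and the following arcs:

- $u^+\to v^-$ of length 0, whenever $u$ and $v$ are adjacent;
- $v^-\to v^+$ of length $x(v)$, for $v$ not on $\mathcal Q$;
- $v^+\to v^-$ of length 0, for $v$ on $\mathcal Q$;
- $v^-\to u^+$ of length 0, when $v$ immediately follows $u$ on a path of $\mathcal Q$.

Let $\pi^\pm(v)$ be the distance from $\{a^-:a\in A\}$ to $v^\pm$. Statements (1) and (2) are immediate, as is $\pi^-\le\pi^+$.

If $v$ immediately follows $u$ on $\mathcal Q$, then $\pi^+(u)=\pi^-(v)$. So the intervals $(\pi^-(v),\pi^+(v)]$ along one path are disjoint, which proves (3).

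For (4), $v$ is not a last vertex of $\mathcal Q$, since then no arc would enter $v^+$. Augment $\mathcal Q$ along a shortest path to $v^+$. The newly used vertices have total weight at most $\pi^+(v)$. ∎

The next lemma uses one $\eta$-cut to increase the number of disjoint light paths by one.

**Lemma 4.3.** *Let $j\ge0$. Suppose every vertex outside $X$ has weight at most $\eta$, and every component of $G-X$ is $(j,\eta)$-linked in $(G,x)$. One can compute a set $Z$ and a weighting $x'\ge x$ with*
$$|Z|\le x(G)/\eta,\qquad x'(G)\le2(j+1)^2x(G),$$
*such that the following holds. For every $\eta$-cut $X'$ for $(G,x')$, every component of $G-(X\cup Z\cup X')$ is $(j+1,\,13(j+1)^3\eta)$-linked in $(G,x)$.*

*Proof.* Apply Lemma 4.1 to $G-X$, obtaining $\mathcal P$ and $Z$. In each component of $G-X$ that contains at least $j+1$ parts, choose $j+1$ of them as *roots*.

For each part $P$ and each root $R$ in the same component, choose a family $\mathcal Q_{P,R}$ of $j$ disjoint $P$–$R$ paths of weight at most $\eta$. Apply Lemma 4.2 in $G$ to this family, with $A=P$, obtaining $\pi^\pm_{P,R}$. For $v$ on $\mathcal Q_{P,R}$, define
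$$y_{P,R}(v)=\min\{\pi^+_{P,R}(v),2\eta\}-\min\{\pi^-_{P,R}(v),2\eta\},$$
and put $y_{P,R}(v)=0$ elsewhere. Integrating (3) over $0<r\le2\eta$ gives $y_{P,R}(G)\le2j\eta$.

Let $x'=x+\sum_{P,R}y_{P,R}$. There are at most $(j+1)x(G)/\eta$ pairs $(P,R)$, which gives the bound on $x'(G)$.

Let $X'$ be an $\eta$-cut for $(G,x')$, and let $U$ be a component of $G-(X\cup Z\cup X')$.

*Claim. If parts $P$ and $P'$ meet $U$, and $R$ is one of their roots, then there are $j+1$ disjoint paths from $P$ to $R\cup P'$ of total $x$-weight at most $2\eta$.*

Take a path $v_0\dots v_m$ from $P\cap U$ to $P'\cap U$ of $x'$-weight at most $\eta$, and write $\pi^\pm=\pi^\pm_{P,R}$. Every vertex $v$ satisfies
$$\min\{\pi^+(v),2\eta\}\le\pi^-(v)+x'(v).$$
By (1) and induction, $\pi^+(v_i)\le x'(v_0\dots v_i)\le\eta$ for all $i$. Applying (4) to $v_m$ proves the claim.

Now let $A,B\subseteq U$ each have weight at least $13(j+1)^3\eta$. Then $U\subseteq\bigcup\mathcal P$, so we can choose $j+1$ parts meeting $A$ and $j+1$ parts meeting $B$.

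Let $F$ consist of these parts, the $j+1$ roots, and the paths given by the claim for $(P,P',R)$ and for $(P',P,R)$. Here $P$ ranges over the parts chosen for $A$, $P'$ over those chosen for $B$, and $R$ over the roots. Then
$$x(F)\le9(j+1)\eta+4(j+1)^3\eta\le13(j+1)^3\eta.$$

Let $|S|\le j$. Some such $P$, $P'$ and $R$ all miss $S$. In $F-S$, the part $P$ is connected to $R$ or to $P'$, and $P'$ is connected to $R$ or to $P$. In every case $P$ and $P'$ lie in the same component. So $S$ does not separate $A$ from $B$ in $F$. By Menger's theorem, $F$ contains $j+1$ disjoint $A$–$B$ paths. ∎

The paths witnessing that a set is linked may leave the set. Corollary 3.4 needs them to stay inside, because its proof reroutes repeatedly. The next lemma shows that it is enough to add one canonical family of paths for each pair of parts.

**Lemma 4.4.** *Let $c\ge1$ and $C_1=20c^216^c$. Let $\mathcal P$ be a family of disjoint connected sets, each of weight at most $3\eta$, all of whose vertices have weight at most $\eta$. Suppose every two of them are joined by $c$ disjoint paths of total weight at most $\eta$. Then one can compute a $(c,C_1\eta)$-self-linked set $J\supseteq\bigcup\mathcal P$, all of whose vertices have weight at most $\eta$.*

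*Proof.* Number the vertices $v_1,\dots,v_n$. Give a vertex set $W$ the *cost*
$$\Bigl(x(W),\ \sum_{v_i\in W}2^i\Bigr),$$
and compare costs lexicographically. Cost is additive, and different sets have different costs.

For each ordered pair $(P,P')$ of distinct parts, use a minimum-cost flow to choose $c$ disjoint $P$–$P'$ paths whose vertex set $W(P,P')$ has least cost. Direct these paths from $P$ to $P'$. Note that $x(W(P,P'))\le\eta$. Let $J$ be the union of the parts and all the sets $W(P,P')$.

*Claim. If $A\subseteq J$ and $x(A)\ge C_1\eta$, then $G[J]$ contains $2c$ disjoint paths of total weight at most $6c\eta$ that start in $A$ and end in distinct parts.*

Suppose we have a family $\mathcal Q$ of $j<2c$ such paths, of weight at most $3j\eta$. Call the $j$ parts containing their last vertices *used*. Apply Lemma 4.2 in $G[J]$. If a vertex $v$ in an unused part has $\pi^+(v)\le3\eta$, then (4) extends the family as required. We suppose there is no such vertex and derive a contradiction.

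For $\eta<r\le3\eta$, put
$$I_r=\{v\in J:\pi^+(v)<r\},\qquad S_r=\{v\in J:\pi^-(v)<r\le\pi^+(v)\}.$$
By (1), every neighbour of $I_r$ in $J\setminus I_r$ lies in $S_r$. By assumption, $I_r$ meets no unused part.

Let $A'$ be obtained from $A$ by deleting the vertices of $\mathcal Q$ and of the used parts. Then $x(A')\ge(C_1-12c)\eta$. By (1) and (2), $A'\subseteq I_r$. So $A'$ meets no part, and each of its vertices lies in some $W(P,P')$.

Call a pair $(P,P')$ *clean* if $W(P,P')$ misses $S_r\setminus V(\mathcal Q)$. If $r$ is uniformly random, then by (2) a vertex $v$ outside $\mathcal Q$ lies in $S_r$ with probability at most $x(v)/(2\eta)$. So each pair is clean with probability at least $1/2$.

Fix $r$ so that the sets $W(P,P')$ of the clean pairs cover at least half the weight of $A'$. Write $I=I_r$ and $S=S_r\cap V(\mathcal Q)$. By (3), $|S|\le j$. The paths of a clean pair enter and leave $I$ only through $S$.

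The *type* of a clean pair $(P,P')$ records:

- which vertices of $S$ have their predecessor on its paths in $I$;
- which vertices of $S$ have their successor on its paths in $I$;
- for each of $P$ and $P'$, which used part it is, or that it is unused.

There are at most $4^j(j+1)^2\le4c^216^c$ types. We show that $W(P,P')\cap I$ depends only on the type.

Let $(P_1,P_1')$ and $(P_2,P_2')$ be distinct clean pairs of the same type, with vertex sets $W_1$ and $W_2$. Their first parts and their second parts cannot both be used, since the pairs would then be equal. By symmetry under reversing paths, assume that $P_1'$ and $P_2'$ are unused. They therefore miss $I$.

Take the arcs of the first family that have an end in $I$, and the arcs of the second family that have no end in $I$. Because the types agree, every vertex in $I$ has the same in-degree and out-degree as in the first family, and every other vertex has the same degrees as in the second. So these arcs form disjoint directed paths and cycles.

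Exactly $c$ paths occur, and they end in $P_2'$. They also start in $P_2$. Indeed, if one starts in $I$, then $P_1$ is used, so $P_1=P_2$.

Thus $(W_1\cap I)\cup(W_2\setminus I)$ contains $c$ disjoint $P_2$–$P_2'$ paths. By the choice of $W_2$, the cost of $W_2\cap I$ is at most that of $W_1\cap I$. The reverse inequality holds by symmetry, so the two sets are equal.

It follows that $x(A')/2\le4c^216^c\eta$. This contradicts $x(A')\ge(C_1-12c)\eta$, and proves the claim.

Finally, let $A,B\subseteq J$ each have weight at least $C_1\eta$. Let $F$ consist of the paths given by the claim for $A$ and for $B$, the parts in which they end, and the chosen paths from each end part for $A$ to each different end part for $B$. Then
$$x(F)\le(24c+4c^2)\eta\le C_1\eta.$$

Consider a set of fewer than $c$ vertices. It misses one of the $2c$ paths from $A$ together with its end part, and likewise for $B$. If these two parts differ, it also misses one of the $c$ paths between them. So it does not separate $A$ from $B$ in $F$. Menger's theorem completes the proof. ∎

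## 5. Rounding, and the proof of Theorem 2

**Proposition 5.1.** *For every $\mathcal F$ there are constants $c,C,\eta>0$ and a polynomial-time algorithm with the following behaviour. Given $(G,x)$, it makes $c$ requests. Each asks for an $\eta$-cut for $(G,x')$, for some weighting $x'\ge x$ with $x'(G)\le Cx(G)$. It then returns one of the following:*

- *an $\mathcal F$-subdivision of $x$-weight at most $1/4$;*
- *a hitting set consisting of the $c$ cuts and at most $Cx(G)$ further vertices.*

*Proof.* Let $h=\max_{H\in\mathcal F}(|V(H)|+|E(H)|)$. Take $c_0$ and $C_0$ from Corollary 3.4, put $c=c_0+h$, and take $C_1$ from Lemma 4.4. Define
$$\eta_0=\eta,\qquad\eta_{j+1}=13(j+1)^3\eta_j,\qquad\varepsilon=C_1\eta_c,$$
where $\eta$ is small enough that $(C_0+h)\varepsilon\le1/4$.

Let $X_0$ be the set of vertices of weight greater than $\eta$. Every set is $(0,\eta)$-linked. Apply Lemma 4.3 for $j=0,\dots,c-1$, using the fact that an $\eta$-cut is also an $\eta_j$-cut. This gives $X_c\supseteq X_0$ such that every component of $G-X_c$ is $(c,\eta_c)$-linked.

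Apply Lemma 4.1 to $G-X_c$ with parameter $\eta_c$, and add the resulting set $Z$ to $X_c$. Call the result $X$. It consists of the $c$ cuts and $O(x(G))$ further vertices.

Every component of $G-X$ lies in a $(c,\varepsilon)$-self-linked set whose vertices have weight at most $\varepsilon$. Indeed, a component of weight less than $\eta_c$ is vacuously such a set. Any other component lies in the union of the parts within one component of $G-X_c$, and Lemma 4.4 applies to those parts.

If $X$ is a hitting set, return it. Otherwise, find an $\mathcal F$-subdivision $M$ in $G-X$. It has at most $h$ components, so it lies in a union of at most $h$ of the self-linked sets.

Let $T$ consist of the branch vertices of $M$, together with the internal vertex of each edge that is subdivided exactly once. Then $|T|\le h$, and $M-T$ is a linkage of order at most $h$. After deleting $T$, the self-linked sets are still $(c_0,\varepsilon)$-self-linked.

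By Corollary 3.4, we can replace $M-T$ by a linkage in $G-T$ for the same pattern, of weight at most $C_0\varepsilon$. This gives an $\mathcal F$-subdivision of weight at most $(C_0+h)\varepsilon\le1/4$. ∎

There are two standard ways to answer the requests.

**Lemma 5.2.**

*(a) For every $(G,x)$, an $\eta$-cut of size at most $\frac{4x(G)}\eta\ln\bigl(2+\frac{4x(G)}\eta\bigr)$ can be found in polynomial time.*

*(b) Suppose $G$ is $K_t$-minor-free and $\Delta>0$. In expected polynomial time, one can find a set $X$ of size $O_t(x(G)/\Delta)$ and disjoint sets, called clusters, with two properties. Every component of $G-X$ lies in a cluster. Any two vertices of a cluster, possibly equal, are joined within it by a path of weight at most $\Delta$. In particular, $X$ is a $\Delta$-cut.*

*Proof.* (a) Choose a vertex $v$ of the remaining graph, and let $\pi(u)$ be the least weight of a $v$–$u$ path in that graph. For $r>0$, put
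$$I_r=\{u:\pi(u)<r\},\qquad S_r=\{u:\pi(u)-x(u)<r\le\pi(u)\}.$$
The set $S_r$ separates $I_r$ from the rest of the remaining graph. Also, $V(r)=\int_0^r|S_s|\,ds$ is at most $x(I_r\cup S_r)$.

Some $r\le\eta/2$ satisfies
$$|S_r|\le\frac4\eta\ln\Bigl(2+\frac{4x(G)}\eta\Bigr)V(r).$$
Otherwise, every such $S_r$ is nonempty, so $V(\eta/4)\ge\eta/4$. Integrating $V'/V$ from $\eta/4$ to $\eta/2$ would then give $V(\eta/2)>x(G)$, which is impossible.

Put $S_r$ in the cut, discard $I_r\cup S_r$, and repeat. The discarded sets are nonempty and disjoint, so summing gives the bound.

(b) Put the vertices of weight greater than $\Delta$ in $X$ and remove them. Give each remaining edge $uv$ length $x(u)+x(v)$, and take the clusters from (T5). For each edge between different clusters, add an end of maximum weight to $X$.

A vertex $v$ is added in this last step only if its ball of radius $2x(v)$ is split. So the expected number added is at most $2\beta x(G)/\Delta$. Resample until the number is at most twice this bound. ∎

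**Proof of Theorem 2(1) and (2).** The inequality $\nu^*\le\tau$ is immediate. By linear programming duality, there is a weighting $x$ with $x(G)=\nu^*$ in which every $\mathcal F$-subdivision has weight at least 1. Proposition 5.1 must therefore return a hitting set. Answer its requests with Lemma 5.2(a) to obtain (1), and with Lemma 5.2(b) to obtain (2). ∎

**Proof of Theorem 2(4).** Take $d$ from (T6). There are arbitrarily large $4d$-regular graphs of girth $\Omega(\log n)$ [6]. In such a graph, every hitting set $Y$ satisfies $2dn-4d|Y|\le dn$, so $\tau\ge n/4$.

Every $\mathcal F$-subdivision contains a cycle, so $\nu^*=O(n/\log n)$. Hence $\tau=\Omega(\nu^*\log(2+\nu^*))$. By (1), $\nu^*$ tends to infinity along these graphs. ∎

For the algorithms, we do not solve the linear program. A *certificate against $x$* is a vector $a\in\mathbb R_{\ge0}^{V(G)}$ such that
$$\sum_va(v)x(v)\le\frac14,\qquad\text{and}\qquad a(Y)\ge1\text{ for every hitting set }Y.$$
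The indicator vector of an $\mathcal F$-subdivision of weight at most $1/4$ is one example. A certificate against a weighting $x'\ge x$ is also a certificate against $x$.

**Lemma 5.3.** *Let $k\ge\max\{1,\tau_{\mathcal F}(G)\}$. Suppose that a procedure, given any weighting $x$ with $x(G)=k$, either succeeds or returns a certificate against $x$. Then we can make it succeed within $3k\ln n+1$ calls.*

*Proof.* Start with $p(v)=1$ for all $v$, and call the procedure on $x=kp/p(G)$. Whenever it returns a certificate $a$, multiply each $p(v)$ by $1+a(v)$ and call it again.

Each update multiplies $p(G)$ by at most $1+1/(4k)$. For a minimum hitting set $Y$, it multiplies $\prod_{v\in Y}p(v)$ by at least $1+a(Y)\ge2$. After $T$ updates, therefore,
$$2^{T/k}\le\max_vp(v)\le ne^{T/(4k)}.$$
So $T\le3k\ln n$. ∎

The entries of all our certificates are ratios of integers at most $2n^2$. So the numbers in this process have polynomially many bits.

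**Proof of Theorem 2(3).** If $\tau=0$, return the empty set. Otherwise, for each $k=1,\dots,n$, run the process of Lemma 5.3 for at most $3k\ln n+1$ calls. The procedure is Proposition 5.1, with requests answered by Lemma 5.2(a), and success means finding a hitting set. Return the smallest hitting set found. The run with $k=\tau$ gives the bound. ∎

## 6. The constant-factor approximation

Fix a proper minor-closed class $\mathcal C$ and a finite set $\mathcal F$ defining it. The hitting sets are now exactly the sets $Y$ with $G-Y\in\mathcal C$. We answer the requests of Proposition 5.1 more cheaply by using a hitting set that we already know.

**Lemma 6.1.** *For all $\eta,\alpha>0$ there are a constant $C_2$ and an expected polynomial-time algorithm with the following property. Given $(G,x)$ and a hitting set $R$, it returns either a certificate against $x$ or an $\eta$-cut of size at most $\alpha|R|+C_2x(G)$.*

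*Proof.* Take $d$ from (T6), and put $N=1+4d+2^{4d}$. Choose an integer $s\ge1$ with
$$4dN\Bigl(1-\frac1{8d}\Bigr)^s\le\alpha.$$
Put $\rho=3^s$ and $\Delta=\min\{\eta,1/4\}/(4\rho+4)$.

The graph $G-R$ excludes a fixed clique minor, so Lemma 5.2(b) applies to it. Let $X_0$ consist of the resulting set and the vertices of $R$ of weight greater than $\Delta$. Then $|X_0|\le C_2x(G)$ for a constant $C_2$. Put $R_0=R\setminus X_0$.

A *cell* is a cluster or a single vertex of $R_0$. Let $B$ be the graph on the cells in which two cells are adjacent if $G$ has an edge between them and they are not both clusters. Every edge of $B$ has an end in $R_0$. A path of $B$ through $m$ cells gives a path of $G$ of weight at most $m\Delta$, between any prescribed vertices of its end cells.

*Step 1: a dense minor of small radius gives a certificate.* Suppose $B$ contains $m\ge1$ disjoint sets, each inducing a connected subgraph of radius at most $\rho$. Let $E$ be the set of adjacent pairs of these sets, and suppose $|E|\ge2dm$.

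For each set, choose a vertex of $G$ in a central cell. For each $e\in E$, join the two chosen vertices by a path $P_e$ that runs first through cells of one set and then through cells of the other. We can take $x(P_e)\le(2\rho+2)\Delta$.

Let $Y$ be a hitting set. The pairs $e$ for which $P_e$ misses $Y$ are the edges of a minor of $G-Y$ with at most $m$ vertices. So there are at most $dm\le|E|/2$ such pairs. Hence
$$a=\frac2{|E|}\sum_{e\in E}\mathbf 1_{V(P_e)}$$
satisfies $a(Y)\ge1$. Also $\sum_va(v)x(v)\le(4\rho+4)\Delta\le1/4$. Thus $a$ is a certificate against $x$.

Below, we form several minors of $B$ whose branch sets have radius at most $\rho$. If one has a subgraph of minimum degree greater than $4d$, we return the corresponding certificate. We may therefore assume that each of them is $4d$-degenerate.

*Step 2: reduce $B$ to size $O(|R|)$.* Let $B_1$ be the subgraph of $B$ induced by $R_0$ and one cluster for each distinct nonempty neighbourhood that a cluster has in $B$.

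To count these clusters, start with an edgeless graph $A$ on $R_0$, and consider the clusters of $B_1$ in turn. If a cluster has two neighbours that are not yet adjacent in $A$, add an edge between them and assign the cluster to one of them.

The final graph $A$ is a minor of $B$ with branch sets of radius at most 1, so it is $4d$-degenerate. It therefore has at most $4d|R|$ edges and at most $2^{4d}|R|$ nonempty cliques. The assigned clusters correspond to its edges. The neighbourhoods of the unassigned clusters are distinct cliques.

So $|V(B_1)|\le N|R|$. Since $B_1$ is also $4d$-degenerate, $|E(B_1)|\le4dN|R|$.

*Step 3: partition $B_1$ with few crossing edges.* Start with the partition of $V(B_1)$ into singleton classes, and repeat the following $s$ times.

Weight each edge of the quotient graph by the number of edges of $B_1$ that it represents. The quotient is $4d$-degenerate, so it is a union of $4d$ forests, and hence of $8d$ star forests. Choose the heaviest of these, and merge the classes in each of its stars.

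Each round multiplies the number of edges between different classes by at most $1-1/(8d)$. It increases the maximum radius of a class from $r$ to at most $3r+1$. So all radii stay at most $\rho$, and at the end at most $\alpha|R|$ edges join different classes.

For each such edge, add one of its ends in $R_0$ to $X_0$. Call the resulting set $X$. It has the required size.

*Step 4: $X$ is an $\eta$-cut.* Let $U$ be a component of $G-X$. If $U$ misses $R$, it lies in one cluster, and there is nothing more to prove.

Otherwise, consider two consecutive vertices of $R$ on a path in $U$. They are adjacent, or they have a common neighbouring cluster in $B$ and hence in $B_1$. Neither is in $X$, so they lie in the same class. Thus all of $U\cap R$ lies in one class.

Every cell meeting $U$ is equal or adjacent to a vertex of $U\cap R$. So any two vertices of $U$ are joined in $G$ by a path of weight at most $(2\rho+3)\Delta\le\eta$. ∎

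**Proof of Theorem 1.** If $G\in\mathcal C$, return the empty set. Otherwise $\tau=\tau_{\mathcal C}(G)\ge1$. Take $c$ and $\eta$ from Proposition 5.1, and put $\alpha=1/(2c)$.

Suppose we have a hitting set $R$. Given a weighting $x$ with $x(G)=k$, run Proposition 5.1 and answer its requests by Lemma 6.1. If a request produces a certificate, or if we obtain a subdivision of weight at most $1/4$, then we have a certificate against $x$. Otherwise we obtain a hitting set of size at most
$$c\alpha|R|+C_3k=\tfrac12|R|+C_3k,$$
where $C_3$ depends only on $\mathcal C$.

For each $k=1,\dots,n$, run the process of Lemma 5.3 with this procedure for at most $3k\ln n+1$ calls. Let $R'$ be the smallest hitting set found. The run with $k=\tau$ succeeds, so
$$|R'|\le\tfrac12|R|+C_3\tau.$$

Start with $R=V(G)$ and repeat this improvement $\lceil\log_2n\rceil$ times. The final hitting set has size at most
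$$1+2C_3\tau\le(2C_3+1)\tau.$$

Randomness is used only in Lemma 5.2(b), where it affects the running time but not the guarantee. The total expected running time is polynomial. ∎

## References

1. I. Abraham, C. Gavoille, A. Gupta, O. Neiman and K. Talwar. Cops, robbers, and threatening skeletons: padded decomposition for minor-free graphs. *SIAM J. Comput.* 48 (2019).
2. H. Brönnimann and M. T. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.* 14 (1995).
3. W. Cames van Batenburg, T. Huynh, G. Joret and J.-F. Raymond. A tight Erdős–Pósa function for planar minors. *Advances in Combinatorics* (2019).
4. J. Chen, R. D. Kleinberg, L. Lovász, R. Rajaraman, R. Sundaram and A. Vetta. (Almost) tight bounds and existence theorems for single-commodity confluent flows. *J. ACM* 54 (2007).
5. A. Czygrinow, M. Hańćkowiak and W. Wawrzyniak. Fast distributed approximations in planar graphs. *DISC* 2008.
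6. P. Erdős and H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. *Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg* 12 (1963).
7. A. Filtser. On strong diameter padded decompositions. *APPROX* 2019; arXiv:1906.09783.
8. F. V. Fomin, D. Lokshtanov, N. Misra and S. Saurabh. Planar F-Deletion: approximation, kernelization and optimal FPT algorithms. *FOCS* 2012; arXiv:1204.4230.
9. J.-O. Fröhlich, K. Kawarabayashi, T. Müller, J. Pott and P. Wollan. Linkages in large graphs of bounded tree-width. arXiv:1402.5549.
10. N. Garg, V. V. Vazirani and M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. *SIAM J. Comput.* 25 (1996).
11. A. Gupta, E. Lee, J. Li, P. Manurangsi and M. Włodarczyk. Losing treewidth by separating subsets. *SODA* 2019; arXiv:1804.01366.
12. B. M. P. Jansen and M. Włodarczyk. Lossy planarization: a constant-factor approximate kernelization for planar vertex deletion. *STOC* 2022; arXiv:2202.02174.
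13. K. Kawarabayashi and A. Sidiropoulos. Polylogarithmic approximation for minimum planarization (almost). *FOCS* 2017; arXiv:1708.04723.
14. K. Kawarabayashi and P. Wollan. A shorter proof of the graph minor algorithm: the unique linkage theorem. *STOC* 2010.
15. P. Kolman and C. Scheideler. Towards duality of multicommodity multiroute cuts and flows: multilevel ball-growing. *STACS* 2011.
16. C.-H. Liu. Packing topological minors half-integrally. *J. London Math. Soc.* 106 (2022).
17. C. Lund and M. Yannakakis. The approximation of maximum subgraph problems. *ICALP* 1993.
18. W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.* 174 (1967).
19. C. Paul, E. Protopapas, D. M. Thilikos and S. Wiederrecht. Obstructions to Erdős–Pósa dualities for minors. *FOCS* 2024; arXiv:2407.09671.
20. N. Robertson and P. Seymour. Graph minors. *J. Combin. Theory Ser. B*: V, 41 (1986); XIII, 63 (1995); XX, 92 (2004); XXI, 99 (2009); XXII, 102 (2012).
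21. N. Robertson and P. Seymour. Excluding disjoint Kuratowski graphs. arXiv:2405.05381.
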